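\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\cA{\mathcal{A}}
\newcommand\cI{\mathcal{I}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\bbC{\mathbb C}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\CP{\mathbb{CP}}
\newcommand\SU{\operatorname{SU}}
\newcommand\PU{\operatorname{PU}}
\newcommand\ind{\operatorname{ind}}
\newcommand\inda{\operatorname{ind}_{\mathrm a}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Td{\operatorname{Td}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}
\title[Range of the equivariant and fractional index]
{The range of the equivariant and fractional index of projective elliptic
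operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We determine which distributions on $\SU(N)$ are
equivariant indices of projective elliptic operators, and which rational
numbers are fractional indices in each dimension. As a consequence, the
Antieau--Williams bound in the topological period-index problem is attained
for every period and every dimension.
\end{abstract}
\maketitle

\section*{Introduction}

We work in the setting of Mathai, Melrose and Singer \cite{MMS06,MMS08}.
Throughout, $X$ is a closed oriented manifold of dimension $d$, possibly
disconnected, and $m=\lfloor d/2\rfloor$. It carries an Azumaya bundle $\cA$
of rank $N\ge2$, with principal $\PU(N)$-bundle $\pi:\cP\to X$. A
representation of $\SU(N)$, or an $\SU(N)$-equivariant bundle on $\cP$, has
\emph{weight} $k$ if each $\zeta$ in the center $\bbZ_N$ acts as $\zeta^k$.
Projective vector bundles are the bundles of weight one. Likewise the group
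of projective elliptic symbols, $K^0(T^*X,\tau^*\cA)$ with $\tau:T^*X\to X$,
is the weight one summand of $K^0_{\SU(N)}(T^*_{\SU(N)}\cP)$. So a symbol
class $\sigma$ has a fractional index $\inda(\sigma)\in\bbQ$ and an
equivariant index $\ind_{\SU(N)}(\sigma)$, which is a distribution on
$\SU(N)$. Give $\SU(N)$ the Haar measure of mass $N$. The main result of
\cite{MMS08} is that
\begin{equation}
\inda(\sigma)=\ind_{\SU(N)}(\sigma)(\phi),
\tag{1}\label{mms}
\end{equation}
where $\phi$ equals $1$ near the identity and has small support. The whole
distribution was later expressed in characteristic classes by Yamashita
\cite{Ya}, for the Dirac operator, and by Paradan \cite{Pa} in general.
Baldare \cite{Ba} treated families. These results compute the index of a
given operator. Here we find the values that the two indices can take.

Call a distribution on $\SU(N)$ \emph{admissible} if it is supported on the
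center and has the form $\sum n_V\chi_V$ with $n_V\in\bbZ$, where $V$ runs over the
irreducible representations of weight one. Theorem~\ref{range} says that the
equivariant indices are exactly the admissible distributions. Moreover, one
of order $k$ occurs in dimension $2k+2$ and in no dimension below $2k$.

To describe the range in a fixed dimension, identify the weights of these
representations with the points of
\[
\Lambda=\{\mu\in\bbZ^N;\ \mu_1+\dots+\mu_N=1\}.
\]
For a polynomial $g$ on $\Lambda$ put
\[
u_g=\sum_V\Big(\sum_{\mu\in\Lambda}g(\mu)\dim V_\mu\Big)\chi_V,
\]
where $V_\mu$ is the weight space. Also put
\[
D(n,m)=n^m\prod_{p\mid n}p^{v_p(m!)}.
\]
Theorems~\ref{range} and \ref{fractional} refine \eqref{mms} to a commutative
diagram of surjections
\begin{equation}
\vcenter{\xymatrix@C=3em{
\bigoplus_{(X,\cA)}K^0(T^*X,\tau^*\cA)
\ar@{->>}[r]^-{\ind_{\SU(N)}}\ar@{->>}[d]_{\inda}
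&\{u_g;\ g(\Lambda)\subset\bbZ,\ \deg g\le m\}
\ar@{->>}[dl]^{u\mapsto u(\phi)}\\
D(N,m)^{-1}\bbZ,
}}
\tag{2}\label{diagram}
\end{equation}
in which $d$ and $N$ are fixed and $X$ runs over spin$^c$ manifolds. For the
vertical arrow $X$ may run over all oriented manifolds. The same is true of
the horizontal arrow if $N$ or $m$ is odd. When both are even, our proof of
this last extension is conditional on a theorem stated by Crowley and Gu
\cite{CG21}; see Remark~\ref{even}. Nothing else depends on that theorem.

The denominators in \eqref{diagram} settle the topological period-index
problem for finite complexes. Antieau and Williams \cite{AW21} proved that a
Brauer class of period $n$ on a finite complex of dimension at most $2m+2$
has index dividing $D(n,m)$. They conjectured that this is sharp when $n$ is
prime to $m!$. Sharpness was known in dimension $6$ \cite{AW14}, and in
dimension $8$ when $4\nmid n$ \cite{Gu19}. Crowley and Gu \cite{CG26} recently
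proved it for odd $n$ in dimensions up to $2p+2$, where $p$ is the least prime
factor of $n$. Theorem~\ref{period} gives it for all $n$ and $m$.\footnote{For
$4\mid n$ in dimension $8$ this contradicts the smaller bound stated in
\cite{Gu20}. Remark~\ref{gu} checks the disputed case directly.}

\section{Central distributions and integer-valued polynomials}

Let $W$ be the symmetric group on $N$ letters. For a polynomial $h$ on
$\Lambda$ write $\bar h$ for its average over $W$, so $u_h=u_{\bar h}$. We
extend polynomials to the affine span of $\Lambda$, which contains
$b=(1/N,\dots,1/N)$.

Let $S=\bbC[[x_1,\dots,x_N]]/(x_1+\dots+x_N)$. The formula
\[
h(\mu)=\ell_h(e^{\mu\cdot x})
\]
identifies polynomials $h$ of degree at most $k$ with linear functionals
$\ell_h$ on $S$ vanishing on series of order greater than $k$. This
identification commutes with $W$, and $h(b)=\ell_h(1)$. For a Laurent
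polynomial $P=\sum_{\mu\in\Lambda}P_\mu z^\mu$ in $\bbZ[\Lambda]$ set
\[
\langle h,P\rangle=\sum P_\mu h(\mu)=\ell_h(P(e^x)).
\]
The symmetric elements of $\bbZ[\Lambda]$ are the virtual characters of weight
one. We compare two groups of symmetric polynomials:
\begin{align*}
\cI_k&=\{h=\bar h;\ \deg h\le k,\ \langle h,P\rangle\in\bbZ
\text{ for all }P\in\bbZ[\Lambda]^W\},\\
\cT_k&=\{\bar g;\ \deg g\le k,\ g(\Lambda)\subset\bbZ\}.
\end{align*}
Clearly $\cT_k\subset\cI_k$. In the coordinates $\mu_1,\dots,\mu_{N-1}$ on
$\Lambda$, the integer-valued polynomials of degree at most $k$ have the basis
\[
\binom{\mu}{a}=\prod_{i<N}\binom{\mu_i}{a_i},\qquad
a\in\bbZ_{\ge0}^{N-1},\quad |a|\le k.
\]

\begin{lemma}\label{dictionary} The map $h\mapsto u_h$ is a bijection from
$\cI_k$ to the admissible distributions of order at most $k$, and
$u_h(\phi)=h(b)$.
\end{lemma}

\begin{proof} Consider conjugation-invariant distributions $u$ which are
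supported on the center and involve only characters of weight one. The last
condition means that $u(\zeta\gamma)=\zeta u(\gamma)$ for $\zeta\in\bbZ_N$. So
$u$ is determined by its part $u_e$ at the identity, which may be any invariant
distribution supported there. If $V$ has weight one then $u\overline{\chi_V}$
is invariant under translation by the center. The coefficient of $\chi_V$ in
$u$ is therefore $N^{-1}u(\overline{\chi_V})=u_e(\overline{\chi_V})$.

Send a class function to its Taylor series along
$\operatorname{diag}(e^{-x_1},\dots,e^{-x_N})$. By Chevalley's restriction
theorem this identifies invariant $k$-jets at the identity with $k$-jets in
$S^W$. Hence the $u_e$ of order at most $k$ correspond to the $\ell_h$ with $h$
symmetric of degree at most $k$. Then
$u_e(\overline{\chi_V})=\langle h,\chi_V\rangle$, so $u=u_h$. This is admissible
exactly when $h\in\cI_k$, and $u(\phi)=\ell_h(1)=h(b)$.
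\end{proof}

\begin{lemma}\label{shift} For every $k$, $N\cI_k\subset\cT_k$ and
$\cI_k\subset\cT_{k+1}$.
\end{lemma}

\begin{proof} Let $W'\subset W$ be the stabilizer of the last letter. The
Newton expansion of $h\in\cI_k$ is
\[
h=\sum_{|a|\le k}h_a\binom{\mu}{a},\qquad h_a=\langle h,Q_a\rangle,\qquad
Q_a=z_N\prod_{i<N}(z_i/z_N-1)^{a_i}.
\]
The coefficient $h_a$ depends only on the orbit $W'a$. The sum of the $Q_{a'}$
over this orbit is $W'$-invariant, so the sum of its $N$ translates under
$W/W'$ lies in $\bbZ[\Lambda]^W$. Pairing with $h$ shows that
$N|W'a|h_a\in\bbZ$. Taking one $a$ from each orbit, we obtain an integer-valued
polynomial
\[
g=\sum_a N|W'a|\,h_a\binom{\mu}{a}
\]
of degree at most $k$ whose $W'$-average is $Nh$. Thus $Nh=\bar g\in\cT_k$.

Now $\mu_Ng$ is integer-valued of degree at most $k+1$. Averaging it first over
$W'$ and then over $W$ gives
\[
\overline{\mu_Ng}=\overline{N\mu_Nh}=(\mu_1+\dots+\mu_N)h=h.\qedhere
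\]
\end{proof}

Let $J_k$ be the group of homogeneous polynomials of degree $k$, with integer
coefficients, in the differences $x_i-x_j$. It embeds in $S$ and spans the part
of degree $k$. The elements of $J_k^W$ are the symmetric integer forms of
degree $k$ that are unchanged by a common translation of the variables.

\begin{proposition}\label{criterion} A polynomial $h\in\cI_k$ belongs to
$\cT_k$ if and only if $\ell_h(f)\in\bbZ$ for all $f\in J_k^W$.
\end{proposition}

\begin{proof} On $\Lambda$ we have
$\mu\cdot x=x_N+\sum_{i<N}\mu_i(x_i-x_N)$. Comparing terms of top degree shows
that the functionals attached to the $\binom{\mu}{a}$, $|a|=k$, are dual to the
basis $\prod(x_i-x_N)^{a_i}$ of $J_k$. So $g\mapsto\ell_g|_{J_k}$ maps the
integer-valued polynomials of degree at most $k$ onto $\Hom(J_k,\bbZ)$. Since
$\ell_{\bar g}=\ell_g$ on $J_k^W$, the condition is necessary.

Conversely, $J_k/J_k^W$ is torsion-free, so $J_k^W$ is a direct summand of
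$J_k$. If the condition holds there is therefore an integer-valued $g$ of degree
at most $k$ with $\ell_g=\ell_h$ on $J_k^W$. The functional $\ell_{h-\bar g}$ is
$W$-invariant and vanishes on $J_k^W$, hence on $J_k$. So $h-\bar g$ lies in
$\cI_{k-1}$, where $\cI_{-1}=0$, and $\cI_{k-1}\subset\cT_k$ by
Lemma~\ref{shift}.
\end{proof}

\begin{lemma}\label{odd} For every $k$, $2k\cI_k\subset\cT_k$. If $k$ is odd
then $k\cI_k\subset\cT_k$.
\end{lemma}

\begin{proof} Let $h\in\cI_k$ and $f\in J_k^W$, and put
$q=\sum x_i^2\,\partial f/\partial x_i$, which is symmetric. The Laurent
polynomials
\[
P_+=z_1^{1-k}f(z_1,\dots,z_N),\qquad
P_-=(-1)^kz_1^{1+k}f(z_1^{-1},\dots,z_N^{-1})
\]
lie in $\bbZ[\Lambda]$. Translation invariance of $f$ gives, modulo terms of
degree at least $k+2$,
\[
P_\pm(e^x)\equiv f\pm\tfrac12q+(1\mp k)x_1f.
\]
So $P=(k+1)P_++(k-1)P_-$ satisfies $P(e^x)\equiv2kf+q$, which is symmetric. By
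Lemma~\ref{shift}, $h=\bar g$ with $g$ integer-valued of degree at most $k+1$.
Hence
\[
2k\,\ell_h(f)=\ell_h(2kf+q)=\ell_g(2kf+q)=\langle g,P\rangle\in\bbZ.
\]
For odd $k$ the same argument applies to $P/2\in\bbZ[\Lambda]$. Now use
Proposition~\ref{criterion}.
\end{proof}

\section{Range of the equivariant index}

Since $\SU(N)$ acts on $\cP$ with finite stabilizers,
$H^*_{\SU(N)}(\cP;\bbQ)=H^*(X;\bbQ)$. Equivariant bundles on $\cP$ thus have
rational Chern classes and Chern characters on $X$. Those of weight zero are
ordinary bundles on $X$. For a representation $V$ write $V_\cP=\cP\times V$.
For $f\in S^W$ let $f(\cP)$ be the value of $f$ at the Chern roots $x_i$ of
$(\bbC^N)_\cP^*$. Then $\ch(V_\cP^*)=\sum e^{\mu\cdot x}\dim V_\mu$ when $V$ has
weight one.

For $\sigma\in K^0(T^*X,\tau^*\cA)$, let $\omega\in H^*(X;\bbQ)$ be the fiber
integral of $\ch(\sigma)\Td(TX\otimes\bbC)$. If $F$ has weight one then
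$\sigma\otimes F^*$ is an ordinary symbol class. We fix the sign of $\omega$ so
that the Atiyah--Singer theorem reads
\begin{equation}
\ind(\sigma\otimes F^*)=\int_X\omega\,\ch(F^*).
\label{AS}
\end{equation}
The first statement below restates Paradan's formula \cite{Pa}.

\begin{proposition}\label{formula} Let $h_\sigma$ be the symmetric polynomial
with $\ell_{h_\sigma}(f)=\int_X\omega f(\cP)$ for $f\in S^W$. Then
$h_\sigma\in\cI_m$ and
\[
\ind_{\SU(N)}(\sigma)=u_{h_\sigma},\qquad
\inda(\sigma)=h_\sigma(b)=\int_X\omega.
\]
\end{proposition}

\begin{proof} The class $f(\cP)$ vanishes if $f$ has order greater than $m$, so
$\deg h_\sigma\le m$. The center acts with weight one on sections, so only
representations $V$ of weight one occur in the index. The multiplicity of such a
$V$ is the ordinary index of $\sigma\otimes V_\cP^*$ \cite[Theorem~3.1]{At}. By
\eqref{AS} this integer is $\langle h_\sigma,\chi_V\rangle$. The formula for
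$\inda$ follows from \eqref{mms} and Lemma~\ref{dictionary}.
\end{proof}

All our examples are of the following kind. Let $X$ be complex and
$\cA=\End(E)$, where $E^*$ is a sum of line bundles with Chern classes
$y_1,\dots,y_N$. On $\cP$ we have $\bbC^N_\cP=L\otimes\pi^*E$ for a line bundle
$L$ of weight one, and so $x_i=y_i-c_1(L)$. Let $\sigma$ be the Dolbeault symbol
twisted by $L$ and by a line bundle $M$ on $X$. Then
$\omega=\Td(X)\ch(M)e^{c_1(L)}$. Since $\sum\mu_i=1$,
\begin{equation}
h_\sigma=\bar g,\qquad g(\mu)=\int_X\Td(X)\ch(M)e^{\mu\cdot y}.
\label{split}
\end{equation}
If $y$ is the class of the hyperplane bundle $H$ on $\CP^j$, the Riemann--Roch
theorem gives the polynomial identity
\begin{equation}
\int_{\CP^j}\Td(\CP^j)e^{(t-j)y}=\binom tj.
\label{RR}
\end{equation}

\begin{lemma}\label{realize} Every element of $\cT_m$ equals $h_\sigma$ for a
symbol class on some spin$^c$ manifold of dimension $d$.
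\end{lemma}

\begin{proof} For $|a|\le m$ take $X=\prod_{i<N}\CP^{a_i}$, with hyperplane
bundles $H_i$, and set
\[
E^*=H_1\oplus\dots\oplus H_{N-1}\oplus\bbC,\qquad M=\bigotimes H_i^{-a_i}.
\]
By \eqref{split} and \eqref{RR}, $g=\binom{\mu}{a}$. The exterior product with a
symbol class of index one on a torus raises the dimension to $d$ and does not
change $h_\sigma$. Disjoint unions and changes of sign of $\sigma$ give all
integer combinations.
\end{proof}

For the converse we must verify the condition in
Proposition~\ref{criterion}. We do so by integrating Chern classes over a bundle
of projective spaces, as in the Becker--Gottlieb transfer. A rational cohomology
class is called integral if it comes from an integer class.

\begin{lemma}\label{integral} Let $\cP$ be a principal $\PU(N)$-bundle over a
closed manifold $Y$, let $F$ and $F'$ be bundles of weight one and of the same
rank $r\ge1$, and let $f\in J_k^W$. Then $rf(\cP)$ and
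$(c_1(F')-c_1(F))f(\cP)$ are integral.
\end{lemma}

\begin{proof} The center acts trivially on the projectivization of $F$, which
therefore descends to a bundle $\rho:Z\to Y$ with fiber $\CP^{r-1}$. The
tautological line bundle $L$ has weight one. So $L\otimes(\bbC^N)_\cP^*$,
$F\otimes L^*$ and $F'\otimes L^*$ are ordinary bundles on $Z$. The first has
Chern roots $x_i+c_1(L)$. As $f$ is translation invariant, $\rho^*f(\cP)$ is an
integer polynomial in the Chern classes of that bundle. By the projection
formula, $(\rho_*c)f(\cP)$ is integral for every integral class $c$ on $Z$.

With $y=-c_1(L)$ we have $\rho_*y^j=0$ for $j<r-1$ and $\rho_*y^{r-1}=1$.
Expanding in powers of $y$ gives
\[
\rho_*c_{r-1}(F\otimes L^*)=r,\qquad
\rho_*\big(c_r(F'\otimes L^*)-c_r(F\otimes L^*)\big)=c_1(F')-c_1(F).\qedhere
\]
\end{proof}

\begin{proposition}\label{upper} For every symbol class,
$2^{d-m}h_\sigma\in\cT_m$. If $X$ is spin$^c$ then $h_\sigma\in\cT_m$.
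\end{proposition}

\begin{proof} We may assume that $X$ is connected. Put
$\epsilon=d-2m\in\{0,1\}$. The components of $\omega$ have degrees congruent to
$\epsilon$ modulo $2$. Let $\omega_\epsilon$ be the one of degree $\epsilon$. For
$f\in J_m^W$,
\begin{equation}
\ell_{h_\sigma}(f)=\int_X\omega_\epsilon f(\cP).
\label{top}
\end{equation}

The bundle $U=TX\oplus\bbR^\epsilon$ is oriented of rank $2(d-m)$. Choose
$s\in K^0(U)$ restricting to $\kappa$ times a Bott generator on each fiber. If $X$
is spin$^c$ we take the Thom class, with $\kappa=1$. In general we take the
signature symbol, with $\kappa=2^{d-m}$. Now $T^*X\oplus U$ is the total space of
the complex bundle $TX\otimes\bbC$ over $X\times\bbR^\epsilon$. The equivariant
Thom isomorphism carries the product $\sigma s$ to a class
\[
\xi\in K^0_{\SU(N)}(\cP\times\bbR^\epsilon)
\]
of weight one. The Todd factors have constant term $1$, so the component of
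$\ch(\xi)$ in degree $2\epsilon$ is $\pm\kappa\omega_0$ if $\epsilon=0$, and
$\pm\kappa\omega_1\theta$ if $\epsilon=1$. Here $\theta$ generates
$H^1_c(\bbR;\bbZ)$.

If $\epsilon=0$, write $\xi=[F']-[F]$ with $F$ and $F'$ of weight one. Then
$\pm\kappa\omega_0$ is the difference of their ranks. If $\epsilon=1$, compactify
$\bbR$ to a circle and write $\xi=[F']-[F]$ over $X\times S^1$. The ranks are now
equal and $\pm\kappa\omega_1\theta=c_1(F')-c_1(F)$. In both cases
Lemma~\ref{integral} shows that $\kappa$ times \eqref{top} is an integer. So
$\kappa h_\sigma\in\cT_m$ by Proposition~\ref{criterion}.
\end{proof}

\begin{theorem}\label{range} Fix $N\ge2$.
\begin{enumerate}
\item A distribution on $\SU(N)$ is the equivariant index of a projective
elliptic symbol, for some $X$ and some $\cA$ of rank $N$, if and only if it is
admissible. If its order is $k$, it occurs in dimension $2k+2$ and in no
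dimension less than $2k$.
\item The distributions that occur on spin$^c$ manifolds of dimension $d$ are
exactly the $u_g$ with $g$ integer-valued on $\Lambda$ of degree at most
$m=\lfloor d/2\rfloor$.
\item If $N$ or $m$ is odd, no others occur on oriented manifolds of dimension
$d$.
\end{enumerate}
\end{theorem}

\begin{proof} By Proposition~\ref{formula} and Lemma~\ref{dictionary}, an index in
dimension $d$ is admissible of order at most $m$. Conversely, an admissible
distribution of order $k$ is $u_h$ with $h\in\cI_k\subset\cT_{k+1}$, so it occurs
in dimension $2k+2$ by Lemma~\ref{realize}. This proves (1). Part (2) is
Lemma~\ref{realize} together with Proposition~\ref{upper}. If $N$ or $m$ is odd,
then $\cI_m/\cT_m$ is annihilated by an odd integer, by Lemma~\ref{shift} or
Lemma~\ref{odd}. The class of $h_\sigma$ in this group is also annihilated by
$2^{d-m}$, so it vanishes.
\end{proof}

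\begin{remark} Thus the least dimension of a spin$^c$ manifold carrying an
admissible $u_h$ of order $k$ is $2k$ or $2k+2$, and
Proposition~\ref{criterion} decides which. It is $2k$ whenever $k$ is prime to $N$,
by Lemmas~\ref{shift} and \ref{odd}. The larger value does occur: the constant
$h=1/N=\overline{\mu_1}$ has order zero but is first realized on $\CP^1$.
\end{remark}

\begin{remark}\label{even} When $N$ and $m$ are both even and $X$ is not spin$^c$,
the arguments above place $h_\sigma$ in $\cI_m\subset\cT_{m+1}$, but not in
$\cT_m$. The class $\omega_\epsilon$ is always integral, as one sees by
restricting to points and loops. By \eqref{top}, $h_\sigma\in\cT_m$ therefore
holds whenever $f(\cP)$ is integral for all $f\in J_m^W$.

This is so for the Clifford bundle of an even-dimensional $X$, which is the case of
the projective Dirac operator. There the $x_i$ are
$\frac12(\pm t_1\pm\dots\pm t_m)$, with $\pm t_j$ the Chern roots of
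$TX\otimes\bbC$. So $f$ is an integer polynomial in the $t_j$, invariant under signed
permutations, and hence an integer polynomial in the Pontryagin classes.

It is so for every $\cA$ if restriction to a maximal torus,
\[
H^{2m}(B\PU(N);\bbZ)\longrightarrow H^{2m}(BT;\bbZ)^W=J_m^W,
\]
is onto. This surjectivity is stated for all $N$ and $m$ in
\cite[Theorem~1.1]{CG21}. Granting that theorem, whose proof we have not verified,
Theorem~\ref{range}(3) holds with no parity assumption.
\end{remark}

\section{Fractional index and the period-index problem}

The \emph{period} of a torsion class $\alpha\in H^3(B;\bbZ)$ on a connected finite
complex $B$ is its order. Its \emph{index} is the greatest common divisor of the
ranks of the Azumaya bundles with Dixmier--Douady class $\alpha$. We use the
following result of Antieau and Williams \cite[Theorem~A]{AW21}:
\begin{equation}
\text{if $\dim B\le2m+2$ and $\alpha$ has period $n$, its index divides $D(n,m)$.}
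\label{AW}
\end{equation}

Choose a model of $K(\bbZ_n,2)$ with finite connected skeleta $B_k$. Let $v$ be the
fundamental class, and let $\alpha_k\in H^3(B_k;\bbZ)$ be its integral Bockstein. For
$k\ge3$ this has period $n$. Also $H^j(B_k;\bbQ)=0$ for $0<j<k$.

Let $w(\cP)\in H^2(X;\bbZ_N)$ be the obstruction to lifting $\cP$ to $\SU(N)$. For
$n\mid N$, say that $\cA$ is \emph{of type $n$} if $w(\cP)$ comes from $H^2(X;\bbZ_n)$
under the inclusion of groups of roots of unity. Every $\cA$ of rank $N$ is of type
$N$.

\begin{lemma}\label{flat} Let $\cA$ be of type $n$ and let $k>d$. If $B_k$ carries an
Azumaya bundle of rank $r$ and class $\alpha_k$, then $r\inda(\sigma)\in\bbZ$ for
every $\sigma\in K^0(T^*X,\tau^*\cA)$.
\end{lemma}

\begin{proof} Represent $v$ by a \v Cech cocycle $c_{ijl}$ with values in the $n$th
roots of unity. On a fine enough cover, the transition functions of the given Azumaya
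bundle lift to maps $g_{ij}$ into $\operatorname{U}(r)$ with
$g_{ij}g_{jl}g_{li}=c_{ijl}$. The $N$th tensor powers of the $g_{ij}$ define an
ordinary bundle $G$ on $B_k$.

By cellular approximation there is a map $\psi:X\to B_k$ such that $\psi^*v$ maps to
$w(\cP)$. After refining the cover, we can therefore lift the transition functions of
$\cP$ to $\SU(N)$ so that their coboundary is $\psi^*c$. Together with the
$\psi^*g_{ij}$, these lifts define a bundle $F$ on $\cP$ of weight one and rank $r$,
with $F^{\otimes N}=\pi^*\psi^*G$. Since $H^j(B_k;\bbQ)=0$ for $0<j\le d$, we get
$\ch(F)^N=r^N$, and hence $\ch(F)=r$. By \eqref{AS} and Proposition~\ref{formula},
$r\inda(\sigma)$ is the ordinary index of $\sigma\otimes F^*$.
\end{proof}

\begin{theorem}\label{fractional} Let $X$ be closed and oriented of dimension $d$, let
$m=\lfloor d/2\rfloor$, and let $\cA$ be of rank $N$ and type $n$. Then
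\[
\inda\big(K^0(T^*X,\tau^*\cA)\big)\subset D(n,m)^{-1}\bbZ.
\]
For every $d$, $N$ and $n\mid N$, equality holds for some such $\cA$ on
$\CP^m\times(S^1)^{d-2m}$.
\end{theorem}

\begin{proof} The inclusion follows from Lemma~\ref{flat} with $k=2m+2$ and from
\eqref{AW}.

On $\CP^m$ take $\cA=\End(E)$ with $E^*=H^{N/n}\oplus\bbC^{N-1}$. Up to sign, $w(\cP)$
is $c_1(E)$ modulo $N$, so $\cA$ is of type $n$. Take $M=H^{j-m}$ in \eqref{split} and
evaluate at $b$. By \eqref{RR} the fractional index is $\binom{j+1/n}{m}$. The $m$th
difference of these numbers in $j$ is $1$, so the range contains $\bbZ$. It also
contains
\begin{equation}
\binom{1/n}{m}=\frac{(1-n)(1-2n)\cdots(1-(m-1)n)}{n^m\,m!}.
\label{binomial}
\end{equation}
The numerator is prime to $n$. At a prime $p\nmid n$ this number is a $p$-adic integer,
because $1/n$ is one. Its denominator in lowest terms is thus $D(n,m)$, which gives
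equality. For odd $d$, multiply by a symbol class of index one on the circle.
\end{proof}

The same example now bounds the index of $\alpha_k$ from below. Integrality of twisted
Chern characters has been used to bound indices from below in algebraic geometry, by
Hotchkiss \cite{Ho}.

\begin{theorem}\label{period} Let $n\ge2$, $k\ge3$ and $m=\lfloor(k-1)/2\rfloor$. The
class $\alpha_k$ on the $k$-skeleton of $K(\bbZ_n,2)$ has period $n$ and index exactly
$D(n,m)$. So $D(n,m)$ is the largest index of a class of period $n$ on a finite complex
of dimension $k$.
\end{theorem}

\begin{proof} Suppose that an Azumaya bundle of rank $r$ represents $\alpha_k$. Since
$2m<k$, Lemma~\ref{flat} applies to the example on $\CP^m$ above, with $N=n$. So $r$
times \eqref{binomial} is an integer, and $D(n,m)$ divides $r$. Hence $D(n,m)$ divides
the index, and \eqref{AW} gives the reverse divisibility.
\end{proof}

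In particular this proves Conjecture~C of \cite{AW21}, which is the case of $n$ prime to
$m!$.

\begin{remark} The Clifford bundle of an oriented manifold of dimension $4j$ is of type
$2$, and $D(2,2j)=2^{4j-s(j)}$, where $s(j)$ is the sum of the binary digits of $j$. The
fractional index of the projective Dirac operator is the $\widehat A$-genus
\cite{MMS06}. In this case Theorem~\ref{fractional} recovers the bound of Atiyah and
Hirzebruch \cite{AH} on its denominator.
\end{remark}

\begin{remark}\label{gu} For $n=4$ and $k=8$, Theorem~\ref{period} gives the index $128$,
whereas \cite{Gu20} states that the index divides $64$. Here is a check that uses no index
theory. If the index divided $64$, then $\alpha_8$ would have a representative of rank
$r=64s$ with $s$ odd, after tensoring with a matrix algebra if necessary. Construct $F$ on
$\CP^3$ as in Lemma~\ref{flat}, for the example above with $N=n=4$. Then $F^*\otimes L$ is
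an ordinary bundle with Chern character $re^{y/4}$, so its total Chern class is
$(1+y/4)^r$. Thus $c_1=16s$ is even, while $c_3=s(r-1)(r-2)/6$ is odd. This violates the
Schwarzenberger condition $c_3\equiv c_1c_2\pmod2$, which every vector bundle on $\CP^3$
satisfies.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AW14} B.~Antieau and B.~Williams, \emph{The topological period-index problem
over 6-complexes}, J. Topol. \textbf{7} (2014), 617--640.

\bibitem{AW21} B.~Antieau and B.~Williams, \emph{The topological period-index
conjecture}, Math. Res. Lett. \textbf{28} (2021); arXiv:2003.10539.

\bibitem{At} M.~F. Atiyah, \emph{Elliptic operators and compact groups}, Lecture Notes in
Math. 401, Springer, 1974.

\bibitem{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{Cohomologie-Operationen und
charakteristische Klassen}, Math. Z. \textbf{77} (1961), 149--187.

\bibitem{Ba} A.~Baldare, \emph{The index of families of projective operators}, Ann.
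K-Theory \textbf{8} (2023), 285--330.

\bibitem{CG21} D.~Crowley and X.~Gu, \emph{On $H^*(BPU_n;\bbZ)$ and Weyl group
invariants}, arXiv:2103.03523.

\bibitem{CG26} D.~Crowley and X.~Gu, \emph{The $p$-local topological period-index problem
in dimensions $2p+2$ and below}, arXiv:2611.04265.

\bibitem{Gu19} X.~Gu, \emph{The topological period-index problem over 8-complexes, I},
arXiv:1709.00787.

\bibitem{Gu20} X.~Gu, \emph{The topological period-index problem over 8-complexes, II},
arXiv:1803.05100.

\bibitem{Ho} J.~Hotchkiss, \emph{Hodge theory of twisted derived categories and the
period-index problem}, preprint, 2022.

\bibitem{MMS06} V.~Mathai, R.~B. Melrose and I.~M. Singer, \emph{Fractional analytic
index}, J. Differential Geom. \textbf{74} (2006), 265--292.

\bibitem{MMS08} V.~Mathai, R.~B. Melrose and I.~M. Singer, \emph{Equivariant and
fractional index of projective elliptic operators}, J. Differential Geom. \textbf{78}
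(2008), 465--473.

\bibitem{Pa} P.-E. Paradan, \emph{Index of projective elliptic operators},
arXiv:1610.05570.

\bibitem{Ya} M.~Yamashita, \emph{Index character associated to the projective Dirac
operator}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\end{thebibliography}

\end{document}
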